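\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\Hp}{\mathbb R^n_+}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pv}{\,\mathrm{p.v.}\!}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Lipschitz free boundaries in nonlocal one-phase problems]{Smoothness and analyticity of Lipschitz free boundaries in nonlocal one-phase problems}
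\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the one-phase free boundary problem for integro-differential operators of order $2s$ with smooth homogeneous kernels. Barrios, Ros-Oton and Weidner showed that $C^{2,\alpha}$ free boundaries are $C^\infty$. We prove that Lipschitz free boundaries and flat free boundaries are $C^\infty$, and that they are real analytic if the kernel is. The results hold for every $s\in(0,1)$ and for any smooth (respectively analytic) positive boundary condition $v/d^s=Q(x,\nu)$. We also show that a global solution whose positivity set is a Lipschitz epigraph is a half-space solution.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about a free boundary is how little regularity has to be assumed in order to conclude that it is smooth. We study this question for nonlocal one-phase problems.

\subsection{The classical problem}

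Let $v$ be positive and harmonic in $\Omega$, with $v=0$ and $|\nabla v|=1$ on $\partial\Omega$. If $\partial\Omega$ is flat or Lipschitz, then it is $C^{1,\alpha}$ \cite{AC81,Caf87,Caf89}, and the hodograph method of \cite{KN77} shows that it is in fact analytic. The same theory recovers the regularity of a domain from that of its Poisson kernel; see \cite{DPR26} for recent results on Lipschitz domains.

\subsection{The nonlocal problem}

Let $n\ge2$, $s\in(0,1)$, and
\begin{equation}\label{L}
\begin{gathered}
Lv(x)=2\pv\int_{\R^n}\big(v(x)-v(y)\big)K(x-y)\,dy,\\
K(z)=K(-z)=|z|^{-n-2s}K(z/|z|)>0,\qquad K|_{\Sp}\in C^\infty .
\end{gathered}
\end{equation}
Given a positive function $Q\in C^\infty(\overline{B_1}\times\Sp)$, we consider functions $v\ge0$ on $\R^n$ such that
\begin{equation}\label{P}
\begin{array}{rcll}
Lv&=&0&\text{ in }\Omega:=\{v>0\}\cap B_1,\\
v/d^s&=&Q(x,\nu)&\text{ on }\partial\Omega\cap B_1 .
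\end{array}
\end{equation}
Here $d$ is the distance to $\partial\Omega$ and $\nu$ is the inner normal. The boundary condition is understood in the viscosity sense (Definition \ref{def:visc}). The nonlocal one-phase problem corresponds to
\[
Q=A(\nu):=c_{n,s}\Big(\int_{\Sp}|\theta\cdot\nu|^{2s}K(\theta)\,d\theta\Big)^{-1/2}.
\]
For a rotation $R$, the integral at $\nu=Re_n$ equals $\int|\theta_n|^{2s}K(R\theta)\,d\theta$. So $A$ is smooth, and it is analytic if $K$ is. The choice $Q=h(x)$ prescribes the nonlocal Poisson kernel of $\Omega$.

For the fractional Laplacian the problem was introduced in \cite{CRS10}, and flat free boundaries are $C^{1,\alpha}$ by \cite{DR12,DSS14}. For $s=\frac12$, De Silva and Savin proved that flat and Lipschitz free boundaries are $C^\infty$ \cite{DS12,DS15a,DS15b}. Lyu \cite{Lyu25} recently proved that flat free boundaries are $C^\infty$ for every $s$. These works use the extension problem, which is not available for \eqref{L}.

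For general kernels, Ros-Oton and Weidner \cite{RW24b} proved that flat free boundaries are $C^{1,\alpha}$ when $Q=A(\nu)$. Barrios, Ros-Oton and Weidner \cite{BRW25} proved that $C^{2,\alpha}$ free boundaries are $C^\infty$, both for $Q=A(\nu)$ and for $Q=h(x)$. They left the step from $C^{1,\alpha}$ to $C^{2,\alpha}$ for future work. We know of no earlier result on Lipschitz free boundaries for general kernels, and of no analyticity result for \eqref{P}, even for $\sqrt{-\Delta}$.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $L$ be as in \eqref{L} and let $v$ be a viscosity solution of \eqref{P}. Then
\[
\partial\Omega\cap B_1\ \text{ Lipschitz}\qquad\Longrightarrow\qquad\partial\Omega\cap B_1\in C^\infty .
\]
If $K|_{\Sp}$ and $Q$ are real analytic, then $\partial\Omega\cap B_1$ is real analytic.
\end{theorem}

Lipschitz means that near each free boundary point, after a rotation, $\Omega$ is the epigraph of a Lipschitz function. The theorem contains \cite[Theorems 1.1 and 1.2]{BRW25}; in the second of these, $h>0$ on $\partial\Omega$ by the Hopf lemma. The analytic case includes the one-phase problem for $(-\Delta)^s$ for every $s$.

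It is enough for the free boundary to be close to a Lipschitz graph.

\begin{theorem}\label{thm:flat}
For every $M\ge0$ there is $\eps>0$, depending only on $n,s,K,Q,M$, with the following property. Let $v$ be a viscosity solution of \eqref{P}, and assume that for some $M$-Lipschitz function $\varphi$,
\begin{equation}\label{close}
\{x_n>\varphi(x')+\eps\}\cap B_1\subset\Omega\subset\{x_n>\varphi(x')-\eps\}.
\end{equation}
Then $\partial\Omega\cap B_{1/2}$ is a $C^\infty$ hypersurface. It is real analytic if $K|_{\Sp}$ and $Q$ are.
\end{theorem}

The case $M=0$ says that flat free boundaries are smooth. It extends the main theorem of \cite{Lyu25} to general kernels and improves its conclusion to analyticity. The third result is a classification of global solutions.

\begin{theorem}\label{thm:bernstein}
Let $Q=Q(\nu)$, and let $v$ be a viscosity solution in all of $\R^n$ such that $\{v>0\}$ is the epigraph of a globally Lipschitz function. Then $v(x)=Q(e)\big((x-x_0)\cdot e\big)_+^s$ for some $e\in\Sp$ and $x_0\in\R^n$.
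\end{theorem}

For minimizers of the nonlocal one-phase functional, the free boundary is $C^{1,\alpha}$ on a relatively open and dense subset, and everywhere if $n=2$ \cite{RW24b}. By Theorem \ref{thm:main} that subset is $C^\infty$, and it is analytic for analytic kernels. We do not address the size of its complement when $n\ge3$.

\subsection{Ideas of the proof}

We apply the partial hodograph transform of \cite{KN77} to $u=v^{1/s}$. This turns \eqref{P} into a nonlinear integral equation in a half-space. Because of a cancellation for odd kernels, the equation is a smooth (or analytic) map on a space of functions that are only $C^{1,\alpha}$ up to the boundary. Its linearization is
\[
L\big((x_n)_+^{s-1}w\big)=0\ \text{ in }\{x_n>0\},\qquad\partial_nw+b\cdot\nabla'w=0\ \text{ on }\{x_n=0\}.
\]
Problems of this type appear in \cite{RW24a,RW24b,BRW25}. We prove a Liouville theorem for it and deduce an a priori estimate by scaling, as in \cite{Sim97}. Smoothness and analyticity then follow directly from $C^{1,\alpha}$, by introducing tangential translations as a parameter. This device goes back to Angenent \cite{Ang90} and was used for the fractional obstacle problem in \cite{KRS19}.

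The improvement of flatness for general $Q$ follows the scheme of De Silva \cite{DeS11} and of \cite{RW24b}, with flatness at all dyadic scales as in \cite{CRSa10}. We use half-relaxed limits \cite{BP88} in place of a partial Harnack inequality.

For general kernels no monotonicity formula is available to classify Lipschitz solutions. We use the cone of monotonicity, as in \cite{Caf87}, and take a direction on its boundary. A rescaling of the solution is almost invariant in this direction, hence flat by induction on the dimension. We then enlarge the scale until the flatness reaches a fixed small threshold, and the Hopf lemma gives a contradiction.

\subsection{Outline}

Section \ref{s:prelim} collects definitions and known linear estimates. Section \ref{s:hodo} studies the hodograph equation, and Section \ref{s:lin} its linearization. Sections \ref{s:flat} and \ref{s:high} prove that flat solutions are $C^{1,\alpha}$, and then smooth or analytic. Section \ref{s:lip} proves the main results.

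\section{Preliminaries}\label{s:prelim}

We write $x=(x',x_n)$, $\Hp=\{x_n>0\}$, $B_r^+=B_r\cap\Hp$, and $\|v\|_{L^1_{2s}}=\int|v|(1+|x|)^{-n-2s}$. We fix $\alpha=s/2$ and set $\omega(x)=(1+|x|)^{1+\alpha}$. Constants may depend on $n,s,K$, uniformly over the rotations of $K$.

\subsection{Viscosity solutions}

We always write $u=v^{1/s}$ and
\[
G(x,p)=|p|\,Q(x,p/|p|)^{-1/s},
\]
so that the free boundary condition reads $G(x,\nabla u)=1$. The function $G$ is positively $1$-homogeneous in $p$. We denote by $\Lambda$ a bound for $\|G\|_{C^2}+\|1/G\|_{L^\infty}$ on $\{|p|=1\}$.

\begin{definition}\label{def:visc}
Let $D$ be open and $f\in C^\infty(D)$. A nonnegative function $v\in L^1_{2s}\cap C(D)$ is a \emph{solution in $D$ with data $(K,G,f)$} if $Lv=f$ in $\Omega=\{v>0\}\cap D$ and the following holds. Whenever $x_0\in\partial\Omega\cap D$, and $\Phi$ is smooth near $x_0$ with $\Phi(x_0)=0$ and $\nabla\Phi(x_0)\ne0$,
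\[
\pm(\Phi_+-u)\ge0\ \text{ near }x_0\qquad\Longrightarrow\qquad\pm\big(G(x_0,\nabla\Phi(x_0))-1\big)\ge0 .
\]
Unless stated otherwise $f=0$. A viscosity solution of \eqref{P} is a solution in $B_1$.
\end{definition}

If $\partial\Omega$ is $C^1$ and $v/d^s$ is continuous up to $\partial\Omega$ with value $Q(x,\nu)$, then the boundary condition above holds, because $\nabla\Phi(x_0)$ must be parallel to $\nu$.

The rescaling $v_{z,r}(x)=r^{-s}v(z+rx)$ is a solution with data $(K,G(z+r\,\cdot,\cdot),r^sf(z+r\,\cdot))$. Composing $v$ with a rotation and a dilation also gives a solution, with data of the same kind. In this way we can normalize a given slope $p$ to be $e_n$.

For $z\in\partial\Omega$, let $E(z,r)$ be the least $\eps$ such that, for some $p$ with $G(z,p)=1$,
\begin{equation}\label{trap}
\big(p\cdot(x-z)-\eps r\big)_+\le u(x)\le\big(p\cdot(x-z)+\eps r\big)_+\qquad\text{in }B_r(z).
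\end{equation}
If two slopes $p,q$ satisfy \eqref{trap}, then $|p-q|\le4\eps$, since $t=t_+-(-t)_+$. We will also use
\begin{equation}\label{power}
(t+a)_+^s-(t-a)_+^s\le Ca|t|^{s-1}\qquad(t\ne0,\ a>0).
\end{equation}

\subsection{Previous results on linear equations}

We use that $L(x_n)_+^s=L(x_n)_+^{s-1}=0$ in $\Hp$, and the following standard facts for $U\in L^1_{2s}$. They are the interior estimates, the Hopf lemma, the two half Harnack inequalities, the exterior ball barrier and the half-space Liouville theorem; see \cite[Sections 2.4, 2.6, 2.7, 3.3]{FR24}.
\begin{itemize}
\item[(F1)] If $LU=f$ in $B_1$, $\beta>0$, and $\beta,2s+\beta\notin\mathbb N$, then
\[
\|U\|_{C^{2s+\beta}(B_{1/2})}\le C\big(\|f\|_{C^\beta(B_1)}+\|U\|_{L^\infty(B_1)}+\|U\|_{L^1_{2s}}\big).
\]
The norm $\|U\|_{C^s(B_{1/2})}$ obeys the same bound with $\|f\|_{L^\infty(B_1)}$ in place of $\|f\|_{C^\beta(B_1)}$.
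\item[(F2)] If $U\ge0$ in $\R^n$, $U\in C^2(B_1)$ and $LU\ge0$ in $B_1$, then $U\ge c\|U\|_{L^1_{2s}}(1-|x|^2)^s$ in $B_1$.
\item[(F3)] If $U\ge0$ is continuous in $B_1$ and $LU\le N$ in $\{U>0\}\cap B_1$, with $N\ge0$, then $U\le C(\|U\|_{L^1_{2s}}+N)$ in $B_{1/2}$. If in addition $U=0$ in a ball $B$ of radius $\theta$ with $0\in\partial B$, then $U\le C_\theta(\|U\|_{L^1_{2s}}+N)\dist(\cdot,B)^s$ near $0$.
\item[(F4)] If $U\in C(\R^n)$, $LU=0$ in $\Hp$, $U=0$ outside $\Hp$, and $|U|\le C(1+|x|)^\beta$ with $\beta<2s$, then $U$ is a multiple of $(x_n)_+^s$.
\end{itemize}

\subsection{Function spaces}

For $\phi\in C^1(\overline{\Hp})$, scalar or vector valued, and for $f:\Hp\to\R$, set
\begin{align*}
[\phi]_X&=\sup_{x\in\Hp}x_n^{s-\alpha}[\nabla\phi]_{C^s(B_{x_n/2}(x))},\qquad\|\phi\|_X=|\phi(0)|+\|\nabla\phi\|_{L^\infty}+[\phi]_X,\\
\|f\|_Y&=\sup_{x\in\Hp}\Big(x_n^{s-\alpha}|f(x)|+x_n^{1-\alpha}[f]_{C^{1-s}(B_{x_n/2}(x))}\Big).
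\end{align*}
These norms define Banach spaces $X$ and $Y$. Summing along chains of balls $B_{x_n/2}(x)$ gives
\begin{equation}\label{chain}
|\nabla\phi(x)-\nabla\phi(y)|\le C[\phi]_X\min\{|x-y|^\alpha,\ x_n^{\alpha-s}|x-y|^s\}.
\end{equation}
Also, $|D^2\phi|\le Nx_n^{\alpha-1}$ implies $[\phi]_X\le CN$.

\section{The equation in hodograph variables}\label{s:hodo}

\subsection{An estimate for odd kernels}

Let $F(z,U,P)$ be smooth on $\{z\ne0,\ |U|\le|z|/2,\ |P|\le1/2\}$, where $U\in\R^m$ and $P\in\R^{m\times n}$. Assume that
\[
F(tz,tU,P)=\sgn(t)|t|^{1-n-2s}F(z,U,P)\qquad\text{for }t\ne0 .
\]
Let $\|F\|$ be the supremum of the derivatives of $F$ of order at most $2$ at points with $|z|=1$. For $\Xi:\overline{\Hp}\to\R^m$ with $|\nabla\Xi|\le1/2$, set
\[
T_F\Xi(x)=\pv\int_{\Hp}y_n^{s-1}F\big(x-y,\ \Xi(x)-\Xi(y),\ \nabla\Xi(y)\big)\,dy .
\]

\begin{lemma}\label{lem:odd}
We have $\|T_F\Xi\|_Y\le C\|F\|\,[\Xi]_X$.
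\end{lemma}

\begin{proof}
Assume $\|F\|=1$. Let $\kappa=[\Xi]_X$, and let $I_\Xi(x,y)$ denote the integrand.

\textbf{Step 1.} If $\ell$ is linear, then $T_F\ell\equiv0$. Indeed, $I_\ell(x,y)=y_n^{s-1}k(x-y)$ with $k$ odd and homogeneous of degree $1-n-2s$. In polar coordinates centered at $x$, the contribution of each non-horizontal line through $x$ is a multiple of
\[
\pv\int_0^\infty\tau^{s-1}\sgn(1-\tau)|1-\tau|^{-2s}\,d\tau .
\]
The substitution $\tau\mapsto1/\tau$ changes the sign of this integral, so it vanishes.

\textbf{Step 2.} Fix $x$. Let $r=x_n$, let $\ell$ be the linear map $\nabla\Xi(x)$, and let $\sigma(t)=\min\{t^\alpha,r^{\alpha-s}t^s\}$. By \eqref{chain},
\begin{equation}\label{I0}
|(I_\Xi-I_\ell)(x,y)|\le C\kappa\,y_n^{s-1}\sigma(|x-y|)\,|x-y|^{1-n-2s}.
\end{equation}
Moreover $\int_{B_t(x)}(y_n)_+^{s-1}dy\le Ct^n\max\{r,t\}^{s-1}$. Summing over dyadic $t$, and using Step 1 and $\alpha<s$,
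\[
|T_F\Xi(x)|\le C\kappa\Big(\sum_{t\le r}r^{\alpha-1}t^{1-s}+\sum_{t\ge r}t^{\alpha-s}\Big)\le C\kappa r^{\alpha-s}.
\]

\textbf{Step 3.} Let $\rho=|x-\bar x|\le r/8$. We show that $|T_F\Xi(x)-T_F\Xi(\bar x)|\le C\kappa r^{\alpha-1}\rho^{1-s}$; larger $\rho$ are covered by Step 2. We subtract $I_\ell$, with the same $\ell$, at both points.

For $y\notin B_{2\rho}(x)$ and $\xi$ on the segment $[x,\bar x]$, \eqref{chain} gives
\[
|\nabla_\xi(I_\Xi-I_\ell)(\xi,y)|\le C\kappa\,y_n^{s-1}\sigma(|x-y|)\,|x-y|^{-n-2s}.
\]
So this region contributes at most
\[
C\kappa\rho\Big(\sum_{\rho\le t\le r}r^{\alpha-1}t^{-s}+\sum_{t\ge r}t^{\alpha-1-s}\Big)\le C\kappa r^{\alpha-1}\rho^{1-s}.
\]

Let $\bar\ell=\nabla\Xi(\bar x)$. By \eqref{I0}, the integrals over $B_{2\rho}(x)$ of $|(I_\Xi-I_\ell)(x,\cdot)|$ and of $|(I_\Xi-I_{\bar\ell})(\bar x,\cdot)|$ obey the same bound. What remains is $(I_{\bar\ell}-I_\ell)(\bar x,y)=y_n^{s-1}k(\bar x-y)$, where $k$ is odd and $|k(z)|\le C\kappa r^{\alpha-s}\rho^s|z|^{1-n-2s}$. Its integral over $B_{2\rho}(x)\setminus B_\rho(\bar x)$ is at most $C\kappa r^{\alpha-1}\rho^{1-s}$. On $B_\rho(\bar x)$, oddness lets us replace $y_n^{s-1}$ by $y_n^{s-1}-\bar x_n^{s-1}=O(r^{s-2}|\bar x-y|)$. This gives the smaller bound $C\kappa r^{\alpha-2}\rho^{2-s}$.
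\end{proof}

\subsection{The nonlinear operator}

Let $\Psi=\id+\Xi:\overline{\Hp}\to\R^n$ with $\|\Xi\|_X<1/4$. Define $v_\Psi(\Psi(y))=y_n^s$, and $v_\Psi=0$ outside $\Psi(\Hp)$. Set
\[
\cN(\Psi)=(Lv_\Psi)\circ\Psi,\qquad\cL\phi(x)=L\big((x_n)_+^{s-1}\phi\big)(x)=2\pv\int_{\Hp}y_n^{s-1}\big(\phi(x)-\phi(y)\big)K(x-y)\,dy .
\]
The last integral converges at infinity if $|\phi|\le C\omega$. By Lemma \ref{lem:odd}, $\cL:X\to Y$ is bounded and annihilates affine functions.

\begin{proposition}\label{prop:N}
The map $\Xi\mapsto\cN(\id+\Xi)$ is $C^\infty$ from $\{\|\Xi\|_X<1/4\}$ to $Y$. It is analytic if $K$ is. Moreover $\cN(\id)=0$ and $D\cN(\id)[\phi e_n]=-s\cL\phi$.
\end{proposition}

\begin{proof}
Since $\dvg(zK)=-2sK$, an integration by parts gives
\[
Lv_\Psi(x)=\frac1s\pv\int\nabla v_\Psi(y)\cdot(x-y)K(x-y)\,dy .
\]
The boundary terms on $\partial B_\eps(x)$ and $\partial B_R(x)$ are $O(\eps^{1-s})$, by oddness, and $O(R^{-s})$. We change variables by $\Psi$. The image of a ball of radius $\eps$ differs from a symmetric set by a set of measure $O(\eps^{n+s})$, so the principal value is not affected. Since $(\nabla v_\Psi\circ\Psi)\det D\Psi=sy_n^{s-1}(\cof D\Psi)e_n$, we obtain $\cN(\id+\Xi)=T_{F_0}\Xi$ with
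\[
F_0(z,U,P)=(z+U)\cdot\big(\cof(I+P)e_n\big)\,K(z+U).
\]

The $j$-th derivative of the integrand in a direction $\Xi_1$, with $\|\Xi_1\|_X\le1/4$, is the integrand of $T_{F_j}(\Xi,\Xi_1)$. Here $F_j$ is the $j$-th derivative of $F_0$ with respect to $(U,P)$ in the direction $(U_1,P_1)$. It satisfies the assumptions of Lemma \ref{lem:odd} with $m=2n$, so $\|T_{F_j}(\Xi,\Xi_1)\|_Y\le C\|F_j\|$. By Taylor's formula and polarization, $\cN$ is $C^\infty$ and these are its derivatives. If $K$ is analytic, then $\|F_j\|\le C^{j+1}j!$, so $\cN$ is analytic.

Finally let $z=x-y$ and $\delta\phi=\phi(x)-\phi(y)$. Then
\[
D\cN(\id)[\phi e_n](x)=\pv\int_{\Hp}y_n^{s-1}\Big(\delta\phi\,(K+z_n\partial_nK)+\nabla_{y'}\delta\phi\cdot z'K\Big)dy .
\]
Integrate the last term by parts in $y'$; the boundary terms vanish as before. The bracket becomes $\delta\phi\,\dvg(zK)=-2s\,\delta\phi\,K$.
\end{proof}

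\subsection{Barriers}

Let $g(x)=(1+\alpha)\int_0^{x_n}\min\{\tau,1\}^\alpha d\tau$. Then $g\in X$ is convex, $0\le g\le2x_n$, and $g=x_n^{1+\alpha}$ for $x_n\le1$. Subtract from $g$ its tangent plane at $x$ and keep only $B_{x_n/2}(x)$ in the integral. This gives $\cL g\le-cx_n^{\alpha-s}$ for $x_n<1/2$.

Given $\phi\in C_c^\infty(\R^n)$, we write $\phi^\pm=\phi\pm\mu g$, where $\mu=\mu(\phi)$ is so large that
\begin{equation}\label{bar}
\mp\cL\phi^\pm\ge\tfrac2s\,x_n^{\alpha-s}\qquad\text{for }0<x_n<1/2 .
\end{equation}
By Proposition \ref{prop:N}, there is $\eps_\phi>0$ such that for $0<\eps\le\eps_\phi$,
\begin{equation}\label{barN}
\pm\cN(\id+\eps\phi^\pm e_n)\ge\eps\,x_n^{\alpha-s}\qquad\text{for }0<x_n<1/2 .
\end{equation}

\section{The linearized problem}\label{s:lin}

Fix $b\in\R^{n-1}$ and let $\cB w=\partial_nw+b\cdot\nabla'w$ on $\partial\Hp$.

\begin{definition}
An upper semicontinuous function $w$ on $\overline{\Hp}$ is a \emph{linear subsolution} if:
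\begin{itemize}
\item $|w|\le C\omega$, $w$ is smooth in $\Hp$, and $\cL w=0$ there;
\item $\cB\phi(x_0)\ge0$ whenever $\phi$ is smooth and $w-\phi$ has a local maximum at $x_0\in\partial\Hp$.
\end{itemize}
It is a \emph{linear solution} if $w$ and $-w$ are linear subsolutions.
\end{definition}

Note that we require equality in the interior. We make two observations.

First, replace $\phi$ by a compactly supported function equal to $\phi+|x-x_0|^2+\kappa x_n$ near $x_0$. This changes $\cB\phi(x_0)$ by the arbitrarily small number $\kappa>0$. Since $g=o(x_n)$, to verify the boundary inequality we may therefore assume that $w-\phi^-$ has a \emph{strict} local maximum at $x_0$.

Second, suppose that $W$ attains its maximum over $B_\rho^+$ at $\bar x\in B_{\rho/2}^+$, and that $W-W(\bar x)\le N\omega$ in $\Hp$. Discarding the integral over $B^+_\rho$, we get
\begin{equation}\label{EP}
\cL W(\bar x)\ge-C_\rho N .
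\end{equation}
In view of \eqref{bar}, this will exclude interior maxima close to the boundary.

\subsection{Sums and limits of solutions}

The first lemma is an analogue of Caffarelli's lemma on the linear behavior at regular boundary points \cite{Caf89}.

\begin{lemma}\label{lem:T}
Let $w$ be a linear subsolution and let $\varphi\in C^\infty(\R^{n-1})$. If $w(\cdot,0)-\varphi$ has a local maximum at $x_0'$, then
\[
\liminf_{t\to0^+}\frac{w(x_0',t)-w(x_0',0)}t\ge-b\cdot\nabla\varphi(x_0').
\]
\end{lemma}

\begin{proof}
Translating and subtracting an affine solution, we may assume that $x'_0=0$, $w(0)=0$ and $\nabla\varphi(0)=0$. Choose $N$ such that $w\le N|x'|^2$ at all points of $\overline{B_2^+}$ where $x_n=0$ or $|x'|\ge1/2$. Let $\phi\in C_c^\infty(\R^n)$ equal $N|x'|^2$ in $B_2$.

We claim that $w\le\phi^-+\lambda x_n$ in $\overline{B_2^+}$ for large $\lambda$. Otherwise $W=w-\phi^--\lambda x_n$ has a positive maximum over $\overline{B_2^+}$, at a point $\bar x$ with $|\bar x'|<1/2$ and $0<\bar x_n\le C/\lambda$. Since $W\le C\omega$ uniformly in $\lambda\ge0$, \eqref{EP} and \eqref{bar} give $\bar x_n^{\alpha-s}\le C$. This is false for large $\lambda$.

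Let $\lambda_0$ be the infimum of all $\lambda$ such that $w\le\phi^-+\lambda x_n$ near $0$. Since $\phi^-\le\phi$, the boundary inequality gives $\lambda_0\ge0$. Suppose that $w(t_ke_n)\le-2\kappa t_k$ for some $\kappa>0$ and $t_k\to0$. Given $\delta>0$, the function $W=\phi^-+(\lambda_0+\delta)x_n-w$ is nonnegative in some $\overline{B_\rho^+}$. Let $U=(x_n)_+^{s-1}W\mathbf 1_{B_\rho}$. Then $LU=\cL\phi^-+O(1)$ in $B^+_{\rho/2}$, so $0\le LU\le Cx_n^{\alpha-s}$ near $0$.

For large $k$, the functions $U_k=t_k^{-s}U(t_k\,\cdot)\ge0$ satisfy $U_k(e_n)\ge\kappa$ and $0\le LU_k\le Ct_k^\alpha x_n^{\alpha-s}$ in $B_4^+$. By (F3), $\|U_k\|_{L^1_{2s}}\ge c\kappa$. By (F2) in the balls $B_1((x',1))$, we get $U_k\ge c\kappa x_n^s$ in $B_{1/2}^+$, with $c$ independent of $\delta$. Hence $W\ge c\kappa x_n$ near $0$. For $\delta<c\kappa$ this contradicts the definition of $\lambda_0$.
\end{proof}

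\begin{lemma}\label{lem:sum}
\begin{itemize}
\item[(a)] The sum of two linear subsolutions is a linear subsolution.
\item[(b)] If $\overline w$ and $-\underline w$ are linear subsolutions and $\overline w=\underline w$ in $\Hp$, then $\overline w=\underline w$ in $\overline{\Hp}$.
\item[(c)] A sequence of linear solutions with $|w_k|\le C\omega$ has a subsequence converging locally uniformly in $\overline{\Hp}$ to a linear solution.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $w_1+w_2-\phi^-$ have a strict maximum over $\overline{B_\rho^+}$ at $0$. Maximize
\[
w_1(x)+w_2(x'+h,x_n)-\phi^-(x)-|h|^2/\delta
\]
over $x\in\overline{B_\rho^+}$ and $|h|\le\rho$. The maximum points $(x_\delta,h_\delta)$ tend to $(0,0)$ as $\delta\to0$. By \eqref{EP} and \eqref{bar}, $x_\delta\in\partial\Hp$ for small $\delta$.

The function $w_1(\cdot,0)$ is touched from above at $x'_\delta$ by a smooth function with gradient $\nabla'\phi(x_\delta)-2h_\delta/\delta$. The function $w_2(\cdot,0)$ is touched from above at $x_\delta'+h_\delta$ by one with gradient $2h_\delta/\delta$. By Lemma \ref{lem:T}, the sum of the two normal difference quotients has lower limit at least $-b\cdot\nabla'\phi(x_\delta)$. By maximality, its upper limit is at most $\partial_n\phi(x_\delta)$. Thus $\cB\phi(x_\delta)\ge0$, and we let $\delta\to0$.

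(b) By (a), $w=\overline w-\underline w$ is a linear subsolution. It vanishes in $\Hp$, so it is nonnegative by semicontinuity. If $w(x_0',0)>0$, then $w(x',0)-|x'-x_0'|^2$ attains its maximum at a point where $w>0$. There the normal difference quotient tends to $-\infty$, contradicting Lemma \ref{lem:T}.

(c) By (F1) and dominated convergence, a subsequence converges locally uniformly in $\Hp$ to some $w$ with $\cL w=0$. Let $\overline w(x)$ and $\underline w(x)$ be the largest and the smallest limit of $w_k(x_k)$ along subsequences with $x_k\to x$.

Suppose that $\overline w-\phi^-$ has a strict local maximum at $x_0\in\partial\Hp$. Along a subsequence, $w_k-\phi^-$ attains its maximum over a fixed half-ball at points $x_k\to x_0$. By \eqref{EP} and \eqref{bar}, $x_k\in\partial\Hp$ for large $k$. Then $w_k-\phi$ also has a local maximum at $x_k$, so $\cB\phi(x_k)\ge0$. Hence $\overline w$ is a linear subsolution, and likewise $-\underline w$. By (b) they give the same function, which implies locally uniform convergence.
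\end{proof}

\subsection{A Liouville theorem}

\begin{proposition}\label{prop:liou}
Every linear solution $w$ is affine.
\end{proposition}

\begin{proof}
\textbf{Step 1.} Let $\eta$ be a real Schwartz function on $\R^{n-1}$ with $\hat\eta\in C_c^\infty(\R^{n-1}\setminus\{0\})$. Let $W=w*\eta$, where the convolution is in $x'$. By Lemma \ref{lem:sum} applied to Riemann sums, $W$ is a linear solution. Because $\hat\eta$ vanishes near $0$, there are Schwartz functions $\eta_j$ with
\begin{equation}\label{repro}
W=W*\eta_0=\sum_{j=1}^{n-1}\partial_jW*\eta_j,\qquad\int\eta_0=0 .
\end{equation}
We claim that $W=0$. If not, for $R\ge2$ choose $x_R=(x'_R,t_R)$ where $|W(x)|(R+|x|)^{-1-\alpha}$ is at least $1-1/R$ times its supremum. The linear solutions $W_R(x)=W(x'+x'_R,x_n)/W(x_R)$ satisfy \eqref{repro}, and
\[
W_R(t_Re_n)=1,\qquad|W_R(x)|\le\frac R{R-1}\Big(1+\frac{|x|}{R+t_R}\Big)^{1+\alpha}.
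\]
If $t_R\ge1$, then (F1) at scale $t_R$ gives $|\nabla W_R(x',t_R)|\le Ct_R^{-1}(1+|x'|)^{1+\alpha}$, and \eqref{repro} gives $1\le C/t_R$. So $t_R$ is bounded.

By Lemma \ref{lem:sum}(c), a subsequence converges as $R\to\infty$ to a linear solution with $|W_\infty|\le1=W_\infty(te_n)$ for some $t\ge0$. By \eqref{repro}, $W_\infty\not\equiv1$. Applying (F2) to $(x_n)_+^{s-1}(1-W_\infty)$, we find that $W_\infty<1$ in $\Hp$, so $t=0$, and that $W_\infty\le1-cx_n$ near $0$. This violates the boundary inequality.

\textbf{Step 2.} By Step 1, the Fourier transform of $w(\cdot,x_n)$ is supported at the origin. By the growth bound, $w=p(x_n)\cdot x'+q(x_n)$.

Any linear solution $\zeta=\zeta(x_n)$ is constant. Indeed, Lemma \ref{lem:T} applied to $\pm\zeta$ gives $\zeta(t)-\zeta(0)=o(t)$, and (F4) applied to $(x_n)_+^{s-1}(\zeta-\zeta(0))$ then gives $\zeta\equiv\zeta(0)$. Apply this to $p_j=w(\cdot+e_j)-w$, which shows that $p$ is constant, and then to $w-p\cdot(x'-bx_n)$.
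\end{proof}

\subsection{An a priori estimate}

Let $X_0$ be the space of scalar functions in $X$ that vanish outside $B_1$.

\begin{proposition}\label{prop:schauder}
For all $\xi\in X_0$ we have $\|\xi\|_X\le C\big(\|\cL\xi\|_Y+\|\cB\xi\|_{C^\alpha(\partial\Hp)}\big)$.
\end{proposition}

\begin{proof}
By \eqref{chain} it suffices to prove $[\xi]_X\le C(\|\cL\xi\|_Y+[\cB\xi]_{C^\alpha})$ for $\xi\in X$. All three quantities are invariant under adding affine functions, under tangential translations, and under $\xi\mapsto r^{-1-\alpha}\xi(r\,\cdot)$. So if the estimate fails, there are $\xi_k\in X$ with
\[
[\xi_k]_X=1,\qquad[\nabla\xi_k]_{C^s(B_{1/2}(e_n))}\ge\tfrac12,\qquad\xi_k(0)=0,\qquad\nabla\xi_k(0)=0,
\]
and $\|\cL\xi_k\|_Y+[\cB\xi_k]_{C^\alpha}\to0$. By \eqref{chain}, $|\xi_k|\le C|x|^{1+\alpha}$, and a subsequence converges in $C^1_{\rm loc}(\overline{\Hp})$ to a linear solution. By Proposition \ref{prop:liou} the limit is affine, hence zero. Thus $(x_n)_+^{s-1}\xi_k\to0$ in $L^1_{2s}$ and locally uniformly in $\Hp$. Now (F1) with $\beta=1-s$ gives $\xi_k\to0$ in $C^{1+s}(B_{1/2}(e_n))$, a contradiction.
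\end{proof}

\section{Improvement of flatness}\label{s:flat}

\subsection{A touching lemma}

The next lemma is used twice to pass to the limit in the free boundary condition: once with $\eps_k\to0$, and once with $\eps_k$ constant.

\begin{lemma}\label{lem:touch}
Fix $\phi\in C_c^\infty(\R^n)$, a sign $\pm$, and a cylinder $\cC=\{|x'|<\rho,\ |x_n|<\rho\}$ with $\rho<1/2$. Let $v_k$ be solutions in $B_1$ with data $(K_k,G_k,f_k)$, where the $K_k$ are rotations of $K$. Assume that $0<\eps_k\le\eps_\phi$ and
\[
\|f_k\|_{L^\infty(B_1)}+\|v_k-(x_n)_+^s\|_{L^1_{2s}}\le C\eps_k .
\]
For the sign $-$, assume also that the top of $\cC$ lies in $\Omega_k$. Let
\[
h_k(x)=x_n-u_k(x)-\eps_k\phi^\pm(x',u_k(x)).
\]
Suppose that $\pm h_k$ attains its minimum over $\overline{\Omega_k}\cap\cC$ at $x_k$, where $x_k\to0$, $u_k(x_k)\to0$ and $|h_k(x_k)|\le C\eps_k$. Then for large $k$,
\[
\pm\Big(G_k\big(x_k,(-\eps_k\nabla'\phi,1)\big)-1-\eps_k\partial_n\phi\Big)\ge0,
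\]
where $\nabla\phi$ is evaluated at $(x_k',0)$.
\end{lemma}

\begin{proof}
Let $\Psi_k(y)=y+(\eps_k\phi^\pm(y)+h_k(x_k))e_n$ and $\bar v_k=v_{\Psi_k}$. The assumption gives $\pm(\bar v_k-v_k)\ge0$ in $\overline{\Omega_k}\cap\cC$, with equality at $x_k$. The inequality holds in all of $\cC$. For the sign $+$ this is clear. For the sign $-$, above any $x\in\cC\setminus\overline{\Omega_k}$ there is a point of $\partial\Omega_k\cap\cC$; there $\bar v_k$ vanishes, and $\bar v_k$ is nondecreasing in $x_n$.

By \eqref{power}, $\|\bar v_k-v_k\|_{L^1_{2s}}\le C\eps_k$. If $x_k\in\Omega_k$, then \eqref{barN} and the ordering in $\cC$ give
\[
\eps_ku_k(x_k)^{\alpha-s}\le\pm L_k\bar v_k(x_k)\le|f_k(x_k)|+C_\rho\|\bar v_k-v_k\|_{L^1_{2s}}\le C\eps_k ,
\]
which is false for large $k$. So $x_k\in\partial\Omega_k$.

Define the smooth function $\Phi$ by $\Phi\big(y+(\eps_k\phi(y)+h_k(x_k))e_n\big)=y_n$. Since $g\ge0$, we have $\pm(\Phi_+^s-\bar v_k)\ge0$. So $\Phi$ is a test function for $v_k$ at $x_k$, and $\nabla\Phi(x_k)=(-\eps_k\nabla'\phi,1)/(1+\eps_k\partial_n\phi)$.
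\end{proof}

\subsection{Flat solutions are $C^{1,\alpha}$}

\begin{proposition}\label{prop:impr}
There is $\eps_0>0$, depending on $K$ and $\Lambda$, with the following property. Let $0<\eps\le\eps_0$, and let $v$ be a solution in $B_{1/\eps_0}$ with data $(K,G,f)$ and $0\in\partial\Omega$. Assume that $|f|\le\eps_0\eps$ and $|G(x,p)-G(0,p)|\le\eps_0\eps|p|$ in $B_{1/\eps_0}$, and that
\[
E(0,2^j)\le2^{j\alpha}\eps\qquad\text{for all integers }j\ge0 .
\]
Then $E(0,1/2)\le2^{-\alpha}\eps$.
\end{proposition}

\begin{proof}
Suppose that there are counterexamples $v_k,\eps_k$ with $\eps_0=1/k$. Normalize the slope at scale $1$ to be $e_n$, so that $G_k(0,e_n)=1$. Along a subsequence the rotated kernels converge, and $G_k(0,\cdot)\to G_0$ in $C^1(\Sp)$. By homogeneity, $\nabla G_0(e_n)=(b,1)$ for some $b$. The slopes at scales $2^j$ and $2^{j+1}$ differ by at most $C2^{j\alpha}\eps_k$. Therefore
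\begin{equation}\label{glob}
(x_n-C\eps_k\omega)_+\le u_k\le(x_n+C\eps_k\omega)_+\qquad\text{in }\R^n .
\end{equation}
Define $w_k=(x_n-u_k)/\eps_k$ on $\overline{\Omega_k}$, and $Z_k=((x_n)_+^s-v_k)/(s\eps_k)$ on $\R^n$. Then $|w_k|\le C\omega$. By \eqref{power}, $|Z_k|\le C\omega|x_n|^{s-1}$, and this bound lies in $L^1_{2s}$.

On compact subsets of $\Hp$ we have $L_kZ_k\to0$, and on compact subsets of $\{x_n<0\}$ we have $Z_k=0$ for large $k$. By (F1) and dominated convergence, a subsequence satisfies $Z_k\to(x_n)_+^{s-1}w$ in $L^1_{2s}$, with $\cL w=0$, and $w_k\to w$ locally uniformly in $\Hp$.

For $x\in\overline{\Hp}$, let $\overline w(x)$ and $\underline w(x)$ be the largest and the smallest limit of $w_k(x_k)$ along subsequences with $\overline{\Omega_k}\ni x_k\to x$. Suppose that $\overline w-\phi^-$ has a strict local maximum at $x_0\in\partial\Hp$. We have $h_k/\eps_k=w_k-\phi^-(x',u_k)$, and $u_k-x_n\to0$ locally uniformly on $\overline{\Omega_k}$. So along a subsequence, Lemma \ref{lem:touch} applies, centered at $x_0$. It gives
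\[
1-\eps_kb\cdot\nabla'\phi(x_0)\le1+\eps_k\partial_n\phi(x_0)+o(\eps_k),
\]
that is, $\cB\phi(x_0)\ge0$. Hence $\overline w$ is a linear subsolution. The other sign shows that $-\underline w$ is one too.

By Lemma \ref{lem:sum}(b), Proposition \ref{prop:liou} and $w_k(0)=0$, we conclude that $\overline w=\underline w=q\cdot x$ with $q\cdot(b,1)=0$. Let $p_k=e_n-\eps_kq$. Then $G_k(0,p_k)=1+o(\eps_k)$, and $u_k=p_k\cdot x+o(\eps_k)$ on bounded subsets of $\overline{\Omega_k}$. At points outside $\overline{\Omega_k}$, moving upwards to $\partial\Omega_k$ shows that $p_k\cdot x\le o(\eps_k)$, again locally uniformly. Thus $u_k$ is trapped on every fixed ball, with slope $p_k/G_k(0,p_k)$ and error $o(\eps_k)$. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:C1a}
There are $\eps_1,r_1,C>0$, depending on $K$ and $\Lambda$, with the following property. If $v$ is a solution in $B_1$ with $0\in\partial\Omega$ and $E(0,1)\le\eps_1$, then there is $p$ with $G(0,p)=1$ such that
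\begin{equation}\label{exp}
(p\cdot x-C|x|^{1+\alpha})_+\le u\le(p\cdot x+C|x|^{1+\alpha})_+\qquad\text{in }B_1,
\end{equation}
and in $\Omega\cap B_{r_1}$,
\begin{equation}\label{der}
|\nabla u-p|\le C|x|^\alpha,\qquad|D^2u|\le Cu^{\alpha-1},\qquad|G(x,\nabla u)-1|\le Cu^\alpha .
\end{equation}
\end{proposition}

\begin{proof}
Let $q$ be a slope for $E(0,1)$. By (F2) in a fixed ball inside $\Omega$, we have $\|v\|_{L^1_{2s}}\le C$. Replace $v$ by $(q\cdot x)_+^s$ outside $B_1$. The new function is a solution in $B_{1/2}$ with $|f|\le C$. For $z\in\partial\Omega\cap B_{r_0}$ we have $|q\cdot z|\le\eps_1$ and $|G(z,q)-1|\le Cr_0$. Hence its excess satisfies
\[
E(z,r)\le2\eps_1/r+Cr_0\qquad\text{for all }r>0 .
\]
Choose $r_0$ small, and then $\eps_1$, so that this is at most $\eps_0$ for $r\ge r_0$.

We apply Proposition \ref{prop:impr} at $z$ successively at the scales $r=2^{-i}r_0$, with $\eps=2^{-i\alpha}\eps_0$. The rescaled right-hand side is $O(r^s)$ and the oscillation of $G$ is $O(r/\eps_0)$. Since $\alpha<s$, the assumptions hold if $r_0$ is small. We obtain $E(z,r)\le Cr^\alpha$. The slopes converge to some $p_z$ with $G(z,p_z)=1$, and \eqref{exp} holds with center $z$ and slope $p_z$. Comparing the expansions at $0$ and at $z$ gives $|p_z-p_0|\le C|z|^\alpha$. Set $p=p_0$.

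Return to the original $v$. Let $x\in\Omega\cap B_{r_1}$, $d=d(x)$, and let $z\in\partial\Omega$ be a closest point. Since $B_d(x)\subset\Omega$, the expansion at $z$ shows that $x-z$ is a positive multiple of $p_z$. Let $\ell(y)=p_z\cdot(y-z)$. Then $L(v-\ell_+^s)=0$ in $B_d(x)$, and by \eqref{power},
\[
|v-\ell_+^s|\le C|y-z|^{1+\alpha}|\ell|^{s-1}\qquad\text{in }B_1 .
\]
Applying (F1) in $B_{d/2}(x)$ gives $|D^j(v-\ell_+^s)(x)|\le Cd^{s+\alpha-j}$ for $j=0,1,2$; the tail converges because $\alpha<s$. For small $r_1$ it follows that $|D^j(u-\ell)(x)|\le Cd^{1+\alpha-j}$ and $u(x)\asymp d$. This proves \eqref{der}.
\end{proof}

\section{Higher regularity of flat free boundaries}\label{s:high}

\subsection{Dependence on parameters}

We use a variant of the implicit function theorem that does not require surjectivity.

\begin{lemma}\label{lem:ift}
Let $X_1,X_2$ be Banach spaces, and let $\cF(t,\xi)\in X_2$ be smooth (respectively analytic) on $\{t\in\R^m:|t|<\delta\}\times\{\xi\in X_1:\|\xi\|<\delta\}$. Assume that $\|D_\xi\cF-T\|\le c$, where $T$ is linear, $c>0$ and $\|T\xi\|\ge2c\|\xi\|$. If $\|\xi_t\|<\delta$ and $\cF(t,\xi_t)=0$ for all $|t|<\delta$, then $t\mapsto\xi_t$ is smooth (respectively analytic).
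\end{lemma}

\begin{proof}
By the mean value inequality,
\[
c\|\xi_{t+h}-\xi_t\|\le\|\cF(t+h,\xi_t)\|=O(|h|).
\]
Let $S(t)=D_\xi\cF(t,\xi_t)$, which is bounded below by $c$. Then $S(t)(\xi_{t+h}-\xi_t)=-D_t\cF\,h+o(|h|)$. So the difference quotients are Cauchy, and $S\,\partial_j\xi_t=-\partial_{t_j}\cF$. The same argument and induction show that if $S$ and $y$ are $C^k$ and $S\eta=y$, then $\eta$ is $C^k$. Hence $\xi_t$ is smooth.

In the analytic case, $\|D^j\cF\|\le N^jj!$ for $j\ge1$, locally uniformly along $(t,\xi_t)$. Fix $t$ and a unit vector $e$, and let $a_k$ be the norm of the $k$-th Taylor coefficient of $\tau\mapsto(t+\tau e,\xi_{t+\tau e})$. Then $a_1\le C$. For $k\ge2$ the first component of the coefficient vanishes, and the equation gives
\[
c\,a_k\le\sum_{j=2}^kN^j\sum_{k_1+\dots+k_j=k}a_{k_1}\cdots a_{k_j}.
\]
So the $a_k$ are majorized by the Taylor coefficients of the analytic solution of $y=C\tau+c^{-1}N^2y^2/(1-Ny)$ with $y(0)=0$. This bound is locally uniform in $t$ and uniform in $e$.
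\end{proof}

\subsection{Smoothness and analyticity}

Let $v$ be as in Proposition \ref{prop:C1a}, and normalize $p=e_n$. By \eqref{der}, $\partial_nu\ge1/2$ in $\Omega$ near $0$. By \eqref{exp}, $u$ vanishes on the bottom and is positive on the top of a small cylinder. So $\Omega$ is an epigraph there, and we can define the hodograph $\psi$ near $0$ in $\overline{\Hp}$ by
\[
u(y',\psi(y))=y_n,\qquad\partial\Omega=\{x_n=\psi(x',0)\}.
\]
Since $\nabla\psi=(-\nabla'u,1)/\partial_nu$, \eqref{der} gives
\begin{equation}\label{psi}
|\nabla\psi-e_n|\le C|y|^\alpha,\qquad|D^2\psi|\le Cy_n^{\alpha-1}.
\end{equation}
In particular $\psi$ and $u$ are $C^{1,\alpha}$ up to the boundary, and $G(x,\nabla u)=1$ on $\partial\Omega$ near $0$.

\begin{proposition}\label{prop:smooth}
The map $t\mapsto\psi(\cdot+(t,0))\in C^1(\overline{B_\rho^+})$ is smooth near $t=0$, for some $\rho>0$. It is analytic if $K$ and $G$ are. In particular, $\partial\Omega$ is smooth, respectively analytic, near $0$.
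\end{proposition}

\begin{proof}
\textbf{Step 1: localization.} Let $r$ be small, $v_r=v_{0,r}$ and $G_r=G(r\,\cdot,\cdot)$. Take $\zeta\in C_c^\infty(B_8)$ with $\zeta=1$ in $B_6$, and set
\[
\phi_0(y)=\zeta(y)\big(r^{-1}\psi(ry)-y_n\big),\qquad\Psi_0=\id+\phi_0e_n .
\]
By \eqref{psi}, $\|\phi_0\|_X\le Cr^\alpha$, and $v_{\Psi_0}=v_r$ in $B_5$. Hence $Lv_{\Psi_0}=f$ in $\{v_r>0\}\cap B_4$, where
\[
f(x)=2\int_{\R^n\setminus B_5}(v_r-v_{\Psi_0})(y)K(x-y)\,dy .
\]
The function $f$ is smooth in $B_4$, and analytic if $K$ is. Both $v_r$ and $v_{\Psi_0}$ tend to $(x_n)_+^s$ in $L^1_{2s}$ as $r\to0$; for $v_r$ this follows from \eqref{exp}. Therefore $\|f\|_{C^3(B_4)}\to0$.

\textbf{Step 2: the parameter.} Take $\chi\in C_c^\infty(B_1)$ with $\chi=1$ in $B_{1/2}$. For small $t\in\R^{n-1}$ and $\xi\in X_0$, let
\[
\Theta_t(y)=y+\chi(y)(t,0),\qquad\Psi_{t,\xi}=\Theta_t+(\phi_0+\xi)e_n .
\]
On $\partial\Hp\cap B_2$, let $\mathcal G(\Psi)=G_r(\Psi,D\Psi^{-\top}e_n)$. Define
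\[
\cF(t,\xi)=\Big(\cN(\Psi_{t,\xi})-\cN(\Psi_0)-\big[f\circ\Psi_{t,\xi}-f\circ\Psi_0\big],\ \ \big[\mathcal G(\Psi_{t,\xi})-\mathcal G(\Psi_0)\big]\Big).
\]
The two square brackets vanish in $B_2\setminus B_1$, and we extend them by zero.

Lipschitz functions supported in $\overline{B_1}$ embed in $Y$. Composition with a smooth (analytic) function is a smooth (analytic) map on Lipschitz and H\"older spaces. Together with Proposition \ref{prop:N}, this shows that $\cF$ is smooth (analytic) with values in $Y\times C^\alpha(\partial\Hp)$.

Let $\xi_t=\phi_0\circ\Theta_t-\phi_0\in X_0$, so that $\Psi_{t,\xi_t}=\Psi_0\circ\Theta_t$. Since $\Theta_t$ preserves $y_n$, we have $v_{\Psi_0\circ\Theta_t}=v_{\Psi_0}$. Hence $\cN(\Psi_0\circ\Theta_t)=\cN(\Psi_0)\circ\Theta_t$ and $\mathcal G(\Psi_0\circ\Theta_t)=\mathcal G(\Psi_0)\circ\Theta_t$. In $B_1$ we have $\cN(\Psi_0)=f\circ\Psi_0$ and $\mathcal G(\Psi_0)=1$. Outside $B_1$ we have $\Theta_t=\id$. Therefore
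\[
\cF(t,\xi_t)=0,\qquad\text{and by \eqref{psi},}\qquad\|\xi_t\|_X\le Cr^\alpha .
\]

\textbf{Step 3: conclusion.} Let $(b,1)=\nabla_pG(0,e_n)$ and $T=(-s\cL,-\cB)$. By Proposition \ref{prop:schauder}, $\|T\xi\|\ge2c\|\xi\|_X$ on $X_0$ for some $c>0$. By Proposition \ref{prop:N} and Step 1, $D_\xi\cF(t,\xi)\to T$ in operator norm as $r+|t|+\|\xi\|_X\to0$. So there is $\delta>0$ such that $\|D_\xi\cF-T\|\le c$ whenever $r,|t|,\|\xi\|_X<\delta$. Fix $r<\delta$ with $Cr^\alpha<\delta$. Lemma \ref{lem:ift} shows that $t\mapsto\xi_t\in X$ is smooth (analytic). Finally, $\xi_t=\phi_0(\cdot+(t,0))-\phi_0$ in $B_{1/2}^+$.
\end{proof}

\section{Lipschitz free boundaries}\label{s:lip}

\subsection{Growth and compactness}

\begin{lemma}\label{lem:growth}
Let $x\in\Omega$, $d=d(x)$, and let $v$ be a solution in $B_{5d}(x)$. Then
\[
v(x)+d\,|\nabla v(x)|+d^{2s}\int_{\R^n}\frac{v(y)\,dy}{(d+|y-x|)^{n+2s}}\le Cd^s .
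\]
If $B_{2d}(x)\setminus\Omega$ contains a ball of radius $\theta d$, then $v(x)\ge c_\theta d^s$.
\end{lemma}

\begin{proof}
Rescale so that $x=0$ and $d=1$, and let $N=\|v\|_{L^1_{2s}}$. By (F1)--(F3), $v(0)+|\nabla v(0)|\le CN$ and $v(y)\ge cN(1-|y|^2)_+^s$. The free boundary condition at a point of $\partial B_1\cap\partial\Omega$ gives $N\le C$.

For the lower bound, slide the given ball towards $0$ until it touches $\partial\Omega$, at some $z\in\overline{B_2}$. Call the resulting ball $B$. By (F3), $v\le C_\theta N\dist(\cdot,B)^s$ near $z$. The free boundary condition at $z$ gives $N\ge c_\theta$, and $v(0)\ge cN$.
\end{proof}

Given $M$ and $G_0=G_0(p)$, let $\cA$ be the set of solutions in $\R^n$ with data $(K,G_0,0)$ whose positivity set is an $M$-Lipschitz epigraph in the direction $e_n$, with $0$ on its boundary. We call $(p\cdot x)_+^s$ with $G_0(p)=1$ a \emph{half-space solution}. By Lemma \ref{lem:growth}, every $V\in\cA$ satisfies
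\begin{equation}\label{Abd}
V\asymp d^s,\qquad|\nabla V|\le Cd^{s-1},\qquad|\nabla V^{1/s}|\le C\qquad\text{in }\{V>0\}.
\end{equation}

\begin{lemma}\label{lem:comp}
Let $v_k$ be solutions in $B_{R_k}$ with data $(K,G_k,0)$, where $R_k\to\infty$, $0\in\partial\Omega_k$, and $G_k\to G_0(p)$ locally uniformly with a common bound $\Lambda$. Assume that \eqref{close} holds in $B_{R_k}$ with $M$-Lipschitz functions $\varphi_k$ and errors tending to $0$. Then a subsequence converges locally uniformly to some $V\in\cA$. If $V$ coincides with a half-space solution in $B_2$, then $E(0,1)\to0$ along this subsequence.
\end{lemma}

\begin{proof}
Along a subsequence, $\varphi_k$ converges locally uniformly. Let $\Omega$ be the epigraph of the limit. By Lemma \ref{lem:growth}, the $v_k$ are locally bounded in $C^s$. The same lemma at $x=Re_n$ bounds their tails outside $B_R$ by $CR^{-s}$. So a subsequence converges, locally uniformly and in $L^1_{2s}$, to a function $V$ with $LV=0$ in $\Omega$. The lower bound in Lemma \ref{lem:growth} shows that $\{V>0\}=\Omega$. The last assertion follows from the uniform convergence of $u_k$ and of $\varphi_k$.

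It remains to check the free boundary condition. Let $u=V^{1/s}$, and let $\Phi$ be a test function with $\pm(\Phi_+-u)\ge0$ near $x_0\in\partial\Omega$. Change coordinates so that $x_0=0$ and $\nabla\Phi(0)=e_n$. Define $\psi_\Phi$ by $\Phi(y',\psi_\Phi(y))=y_n$. Then $\psi_\Phi=y_n+O(|y|^2)$, and $\pm(x_n-\psi_\Phi(x',u))\ge0$ on $\overline\Omega$ near $0$.

Take $\phi\in C_c^\infty(\R^n)$ equal to $\mp(y_n+|y'|^2)$ in $B_1$, and fix $0<\eps\le\eps_\phi$. After a rescaling we have $|\psi_\Phi-y_n|\le\frac\eps4(y_n+|y'|^2)$ in $B_1^+$. Let $h=x_n-u-\eps\phi^\pm(x',u)$. Since $\mu g(y)\le y_n/2$ for small $y_n$, on $\overline\Omega$ near $0$ we have
\[
\pm h\ge\pm\big(x_n-\psi_\Phi(x',u)\big)+\tfrac\eps4\big(u+|x'|^2\big).
\]
So $\pm h$ has a strict minimum at $0$ in a small cylinder. For the sign $-$, the top of the cylinder lies in $\{\Phi>0\}\subset\Omega$. Since $u_k\to u$ and $\overline{\Omega_k}\to\overline\Omega$ locally, Lemma \ref{lem:touch} applies with $\eps_k=\eps$. In the limit it gives $\pm(G_0(e_n)-1)\ge-\eps$. Let $\eps\to0$.
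\end{proof}

\subsection{Classification of global solutions}

\begin{proof}[Proof of Theorem \ref{thm:bernstein}]
We show that every $V\in\cA$ is a half-space solution. The set $\cA$ is invariant under $V\mapsto V_{z,r}$ for $z\in\partial\{V>0\}$. By Lemma \ref{lem:comp} it is compact under locally uniform convergence. The function
\[
\Fl(V)=\min_{G_0(p)=1}\|V^{1/s}-(p\cdot x)_+\|_{L^\infty(B_2)}
\]
is continuous on $\cA$. By Lemma \ref{lem:comp}, there is $\delta>0$ such that $\Fl(V)\le\delta$ implies $E(0,1)\le\eps_1$.

\textbf{Step 1: monotonicity.} Let $V\in\cA$, $\Omega=\{V>0\}$ and $h_n\ge M|h'|$. We claim that $Z=V-V(\cdot+h)\le0$. By \eqref{Abd}, $m=\sup Z$ is finite. We have $LZ=0$ in $\Omega$ and $Z\le0$ outside $\Omega$. Suppose that $m>0$, and let $x\in\Omega$. The nonnegative function $m-Z$ is at least $m$ on a fixed fraction of $B_{2d(x)}(x)$. By (F2), $m-Z(x)\ge cm$ with $c$ independent of $x$. This contradicts the definition of $m$.

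\textbf{Step 2: an extremal direction.} Let $V$ be invariant under translations by a subspace $S$. We argue by downward induction on $\dim S$; the case $\dim S=0$ is the theorem. If $\dim S=n-1$, then $\Omega$ is a half-space, and we conclude by (F4) and the free boundary condition.

Let $\dim S\le n-2$, and choose $\tau\perp e_n$ with $\tau\notin S+\R e_n$. The set of $\lambda$ such that $V$ is nondecreasing in the direction $\lambda e_n-\tau$ is closed. It contains $M|\tau|$ by Step 1, and it contains no $\lambda<-M|\tau|$. Let $\lambda$ be its minimum, and let $e=\lambda e_n-\tau\notin S$.

With $u=V^{1/s}$, we have $\inf_\Omega\partial_eu=0$; otherwise, as $\nabla u$ is bounded, we could decrease $\lambda$. Choose $z_k\in\partial\Omega$ and $r_k>0$ with
\begin{equation}\label{inf}
\partial_eu(z_k+r_ke_n)\to0 .
\end{equation}

\textbf{Step 3: limits of rescalings.} Suppose that $R_k\ge r_k$, $V_{z_k,R_k}\to W\in\cA$, and $t_k=r_k/R_k\to t$. Assume that either $t>0$, or $\Fl(V_{z_k,R_k})\le\delta$ for all $k$. We claim that $W$ is a half-space solution. As $W$ is invariant under $S$, by the induction hypothesis it suffices to show that $\partial_eW\equiv0$. Note that $\partial_eW\ge0$, that $\partial_eW\in L^1_{2s}$ by \eqref{Abd}, and that $L(\partial_eW)=0$ in $\{W>0\}$.

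If $t>0$, then \eqref{inf} and (F1) give $\partial_eW(te_n)=0$. By (F2), $\partial_eW\equiv0$.

If $t=0$, then Proposition \ref{prop:C1a} applies to each $V_{z_k,R_k}$ and to $W$. Let $p_k$ and $p$ be the slopes at the origin. By the first bound in \eqref{der} we have $p_k\to p$, and with \eqref{inf} we get $e\cdot p=0$. Change coordinates so that $p=e_n$; then $e$ is tangential. Let $\psi$ be the hodograph of $W$, and set
\[
\zeta(y)=-\partial_e\psi(y)=\frac{\partial_eW}{\partial_nW}\big(y',\psi(y)\big)\ge0 .
\]
By Proposition \ref{prop:smooth}, $\zeta$ is $C^1$ up to $\partial\Hp$ near $0$. Since $\zeta(0)=0$, we have $\nabla'\zeta(0)=0$. The free boundary condition reads $\partial_n\psi=G_0(-\nabla'\psi,1)$ on $\partial\Hp$. Differentiating it in the direction $e$ gives $\partial_n\zeta(0)=-\nabla_{p'}G_0(e_n)\cdot\nabla'\zeta(0)=0$.

Suppose that $\partial_eW\not\equiv0$. The free boundary of $W$ is smooth near $0$, so (F2) in an interior tangent ball gives $\partial_eW(\rho e_n)\ge c\rho^s$ for small $\rho$. Since $\partial_nW(\rho e_n)\le C\rho^{s-1}$, we get $\partial_n\zeta(0)>0$. This contradiction proves the claim.

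\textbf{Step 4: conclusion.} By Step 3 with $R_k=r_k$, we have $\Fl(V_{z_k,r_k})\to0$ along a subsequence. Suppose that for every large $k$ there is $R>r_k$ with $\Fl(V_{z_k,R})>\delta$. By continuity in $R$, we can choose $R_k>r_k$ with $\Fl(V_{z_k,R_k})=\delta$. A subsequential limit $W$ satisfies $\Fl(W)=\delta$. But by Step 3 it is a half-space solution, which is impossible.

So for some $k$ we have $\Fl(V_{z_k,R})\le\delta$ for all $R\ge r_k$. By \eqref{der}, the oscillation of $\nabla u$ in $\Omega\cap B_\rho(z_k)$ is at most $C(\rho/R)^\alpha$ whenever $\rho\le r_1R$. Letting $R\to\infty$, we find that $\nabla u$ is constant in $\Omega$. Hence $V$ is a half-space solution.
\end{proof}

\subsection{Proof of the regularity theorems}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Suppose that the statement fails. Then there are solutions $v_k$ satisfying \eqref{close} with $\eps=1/k$, and points $z_k\in\partial\Omega_k\cap B_{1/2}$ near which $\partial\Omega_k$ is not a smooth (respectively analytic) hypersurface. We may assume that $z_k\to z$.

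Let $r_k=k^{-1/2}$. The rescalings $(v_k)_{z_k,r_k}$ satisfy the assumptions of Lemma \ref{lem:comp}, with $G_0=G(z,\cdot)$ and errors $k^{-1/2}$. By Theorem \ref{thm:bernstein}, their subsequential limit is a half-space solution. Hence $E(z_k,r_k)\le\eps_1$ for some large $k$. By Propositions \ref{prop:C1a} and \ref{prop:smooth}, $\partial\Omega_k$ is smooth (respectively analytic) near $z_k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $z\in\partial\Omega\cap B_1$. After a rotation, and for small $r$, the positivity set of $v_{z,r}$ in $B_1$ is a Lipschitz epigraph. So \eqref{close} holds for every $\eps>0$, and Theorem \ref{thm:flat} applies.
\end{proof}

\end{document}
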